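# The Gaiotto equivalence for GL(M|N) at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Travkin and Yang identified the twisted Gaiotto category of $GL(M|N)$ with representations of the quantum supergroup for generic twisting $\kappa$. We treat every rational non-integral $\kappa$ and all $0\le M\le N$. The Gaiotto category is t-exactly equivalent to the bounded derived category of finite-dimensional representations of Lusztig's form of $U_q(\mathfrak{gl}(M|N))$, where $q=e^{\pi i\kappa}$. The main step identifies twisted perverse sheaves on the enhanced nilpotent cone with modules over a $q$-Schur superalgebra.

## 1. Introduction

### 1.1. The two categories

Let $\mathbf K=\mathbb C((t))$, $\mathbf O=\mathbb C[[t]]$ and $N\ge1$. Let $\mathrm{Gr}_N$ be the space of lattices in $\mathbf K^N$. Write $\varepsilon_i$ for the standard basis, $L_0=\mathbf O^N$, and $\deg(gL_0)=\operatorname{val}\det g$.

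For $0\le m<N$, let $R_m\cong\mathbb G_a^m$ be the group of lower unitriangular matrices whose off-diagonal entries lie in row $m+1$. Put
$$U_m=R_{m+1}\cdots R_{N-1},\qquad \psi(u)=\operatorname{Res}_{t=0}\sum_{i>m}u_{i+1,i}.$$

For $M<N$, the *Gaiotto category* $\mathcal G_M=\mathcal G_M^\kappa$ consists of $(GL_M(\mathbf O)\ltimes U_M(\mathbf K),\psi)$-equivariant complexes of D-modules on $\mathrm{Gr}_N$, twisted by the $\kappa$-th power of the determinant bundle. Their $!$-stalks must be finite-dimensional and vanish outside finitely many orbits. This is the locally compact category of [TY1], with the t-structure defined there. For $M=N$, one uses twisted $GL_N(\mathbf O)$-equivariant complexes on $\mathrm{Gr}_N\times\mathbf K^N$ as in [BFGT]; see §7.2.

Let $U_q$ be Lusztig's divided power form of quantum $\mathfrak{gl}(M|N)$ [DLZ, §2], specialized at $q=e^{\pi i\kappa}$. Let $\mathrm{Rep}_q(M|N)$ be the category of its finite-dimensional weight modules, with parity determined by the weight. Allowing super coefficients in $\mathcal G_M$ and arbitrary parities in $\mathrm{Rep}_q(M|N)$, as in [TY1], doubles both categories.

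A weight $\xi=(\lambda|\theta)\in\mathbb Z^M\times\mathbb Z^N$ contributes $X^\lambda Y^\theta$ to a character. It is *dominant* if $\lambda$ and $\theta$ are non-decreasing. For $M<N$, the *mixed order* is defined by the sequence
$$(\theta_1,\lambda_1,\dots,\theta_M,\lambda_M,\theta_{M+1},\dots,\theta_N).\tag{1.1}$$
We write $\eta\le\xi$ if the total sums agree and every initial partial sum for $\eta$ is at least the corresponding one for $\xi$. The simple objects in the heart of $\mathcal G_M$ are sheaves $\mathrm{IC}_\xi$ indexed by certain dominant weights.

### 1.2. Previous results

* For generic $\kappa$, the braided equivalence $\mathcal G_M\simeq D^b\mathrm{Rep}_q(M|N)$ is due to Gaitsgory [G] for $M=0$, to Braverman–Finkelberg–Travkin [BFT] for $M=N-1$, and to Travkin–Yang [TY1] for $0<M<N-1$.
* For integral $\kappa$, the answer is a degenerate supergroup instead [BFGT, TY0].
* For $M=0$, roots of unity were treated by Campbell–Dhillon–Raskin [CDR].
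* For $q$ of prime order $p$, Popkovich [P] matched the simple objects of $\mathcal G_M$ with the simple $GL(M|N)$-modules in characteristic $p$.
* Under conditions on $q$, Travkin–Yang [TY2] proved an Iwahori version at roots of unity, for category $\mathcal O$ of the *mixed* quantum supergroup. They also related $\mathcal G_M$ to the *small* quantum supergroup.

The equivalence for $\mathcal G_M$ itself at roots of unity is raised as a problem in the introduction of [TY1], where it is expected when $q$ avoids small torsion. It is stated as Conjecture 1.1.3 in [TY2] and left open there.

### 1.3. New results

**Theorem A.** *Let $\kappa\in\mathbb Q\setminus\mathbb Z$, $q=e^{\pi i\kappa}$ and $0\le M\le N$. There is a t-exact equivalence*
$$\mathcal G^\kappa_M\simeq D^b\mathrm{Rep}_q(M|N).$$
*For $M<N$, it sends $\mathrm{IC}_{(\lambda|\theta)}$ to the simple module whose character is $X^\lambda Y^\theta$ plus lower terms in the mixed order.*

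No small orders are excluded. In particular $q^2=-1$ is allowed.

Let $\mathfrak N_d$ be the enhanced nilpotent cone, consisting of pairs $(x,v)\in\mathfrak{gl}_d\times\mathbb C^d$ with $x$ nilpotent. Its $GL_d$-orbits $\mathcal O_{\mu;\nu}$ are indexed by bipartitions of $d$. Let $\mathcal P_d$ be the category of $\det^\kappa$-twisted equivariant perverse sheaves on it. Let $c_{\mu;\nu}(F)$ be the multiplicity of the conormal variety of $\mathcal O_{\mu;\nu}$ in the characteristic cycle of $F$. Using monomial symmetric functions, put
$$\operatorname{ch}F=\sum_{\mu,\nu}c_{\mu;\nu}(F)\,m_\nu(X)\,m_\mu(Y).$$
Write $(\operatorname{ch}F)_{M|N}$ for its specialization to $X_1,\dots,X_M,Y_1,\dots,Y_N$.

**Theorem B.** *Let $\kappa\in\mathbb Q\setminus\mathbb Z$. For all $M,N$ there is a Serre quotient functor from $\mathcal P_d$ onto the category of finite-dimensional modules over the $q$-Schur superalgebra $S_q(M|N,d)$. It sends $F$ to a module with character $(\operatorname{ch}F)_{M|N}$. It is an equivalence if $M,N\ge d$.*

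Thus the weight multiplicities of simple modules at roots of unity are multiplicities in characteristic cycles of IC sheaves.

**Scope.** We do not prove compatibility with fusion or braiding, which the generic theorems include. The equivalence in Theorem A is assembled by a compactness argument and is not claimed to be canonical.

### 1.4. Method

At a root of unity, every representation becomes polynomial after tensoring with a one-dimensional module. Likewise, every Gaiotto sheaf comes from some $\mathcal P_d$ after a translation. This reduces Theorem A to Theorem B.

We borrow several ideas. The link between $\mathfrak N_d$ and the affine Grassmannian is from [FGT], and Theorem B is analogous to Mautner's theorem on Schur algebras [Ma]. The Fourier transform of $\mathcal P_d$ is the category of admissible modules of Gan–Ginzburg [GG]; see also [BB]. Our restriction and KZ functors are modelled on [BE] and [GGOR]. The use of the real-part map in §4 follows Kapranov–Schechtman [KaS]. Section 5 uses a categorical Bernstein–Zelevinsky derivative, with techniques of Beraldo [Be] and Raskin [R].

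## 2. Algebraic preliminaries

Let $H_d$ be the Hecke algebra of $\mathfrak S_d$, with relation $(T_i-q^2)(T_i+1)=0$. Its one-dimensional ideals are spanned by the symmetrizer $\sum T_w$ and the antisymmetrizer $\sum(-q^2)^{-l(w)}T_w$. These coincide if $q^2=-1$. The automorphism $T_i\mapsto q^2-1-T_i$ exchanges the two ideals. Rescaling the generators identifies the Hecke algebras for $q$ and $q^{-1}$, so the sign convention for $\kappa$ will not matter.

For $\xi\in\mathbb N^{M+N}$ of sum $d$, let $z_\xi\in H_d$ be the product of the symmetrizers of the first $M$ blocks and the antisymmetrizers of the last $N$ blocks. Put $\mathbb T=\bigoplus_\xi z_\xi H_d$.

We define $S_q=S_q(M|N,d)$ by forming $\operatorname{End}_{H_d}\mathbb T$ over $\mathbb Z[\mathsf v^{\pm1}]$ and then specializing $\mathsf v$ to $q$. Its dimension is independent of $q$. It acts faithfully on $\mathbb T$, because a commutant over $\mathbb C[\mathsf v^{\pm1}]$ is a saturated sublattice. We use the following facts.

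**(S1)** $U_q$ surjects onto $S_q$ ([EK, DG]; see [DLZ, §3]). Hence $S_q$ is generated by the weight projections and the images of $E_i^{(r)},F_i^{(r)}$, with $r=1$ at the odd simple root. Up to nonzero scalars, these act on $z_\xi H_d$ as composites
$$z_\xi H_d\subset z_\gamma H_d\longrightarrow z_{\xi'}H_d,\qquad z_\gamma h\mapsto z_{\xi'}h.$$
Here $\gamma$ is obtained by splitting $r$ letters off a block of $\xi$, and $\xi'$ by merging them with the adjacent block.

**(S2)** The kernel of $U_q\to S_q$ is generated by the Cartan relations saying that all weights lie in $\mathbb N^{M+N}$ and have sum $d$ [DLZ, Theorem 4.3]. So $S_q$-mod is the Serre subcategory of $\mathrm{Rep}_q(M|N)$ with these weights.

**(S3)** Simple modules are determined by their standard highest weights, hence by their characters. If $\kappa$ has denominator $\ell\ge2$, the simple modules with highest weights $(\ell,\dots,\ell|0)$ and $(0|\ell,\dots,\ell)$ are one-dimensional. Indeed, these weights vanish on the even coroots and $[\ell]_q=0$, so all $F_i^{(r)}$ with $r>0$ kill the highest vector.

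We also need two formal facts.

**(F1)** Say that an exact functor $W$ *lifts subobjects* if every subobject of $WA$ comes from a subobject of $A$. Serre quotient functors, inclusions of Serre subcategories, and their composites have this property. Such a functor has essential image closed under subquotients. It becomes fully faithful after dividing by its kernel, as one sees by lifting the graph of a morphism.

**(F2)** Call a category $\mathcal D$ with a bounded t-structure *effaceable* if every map $F\to F'[i]$, with $i>0$ and $F,F'$ in the heart, is killed by an epimorphism onto $F$. This is equivalent to $D^b(\mathcal D^\heartsuit)\simeq\mathcal D$ [BBD, 3.1.16]. Suppose $\mathcal D\to\mathcal D'$ is t-exact and has a fully faithful right adjoint. It is then a Verdier quotient, and a Serre quotient on hearts. Effaceability passes from $\mathcal D$ to $\mathcal D'$, because $D^b(\mathcal A)/D^b_{\mathcal S}(\mathcal A)\simeq D^b(\mathcal A/\mathcal S)$ for a Serre subcategory $\mathcal S$ [Mi].

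## 3. The enhanced nilpotent cone

In this section $\kappa\in\mathbb C$ is arbitrary. Put $G=GL_d$ and $\mathfrak X_d=\mathfrak{gl}_d\times\mathbb C^d$. We use standard microlocal sheaf theory [KS].

### 3.1. Orbits and the derived category

Regard $E=\mathbb C^d$ as an $\mathbf O$-module on which $t$ acts by $x$. We recall three facts from [AH, §§2–3].

* $\mathcal O_{\mu;\nu}$ is represented by $E=\bigoplus_i\mathbf O/t^{\mu_i+\nu_i}$ and $v=(t^{\nu_i})_i$.
* On this orbit, $E/\mathbf Ov$ has Jordan type $(\nu_1+\mu_2,\nu_2+\mu_3,\dots)$.
* If $v$ lies in a submodule of type $\mu$ with quotient of type $\nu$, then $(x,v)\in\overline{\mathcal O}_{\mu;\nu}$.

Stabilizers are open subsets of affine spaces, hence connected. Each orbit therefore carries at most one simple twisted local system, of rank one. Twisted equivariant coherent D-modules supported on $\mathfrak N_d$ are regular holonomic, and we identify them with perverse sheaves.

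The union of the conormal bundles to the orbits is
$$\Lambda=\{(x,y,v,j):[x,y]+vj=0,\ x\text{ nilpotent}\},\qquad j\in(\mathbb C^d)^*.$$
Let $\Lambda_{\mu;\nu}$ denote its components. Put $\Lambda_d^+=\Lambda_{(d);\varnothing}$ and $\Lambda_d^-=\Lambda_{\varnothing;(d)}$. We have $j=0$ on $\Lambda_d^+$ and $v=0$ on $\Lambda_d^-$. On both, $x$ is generically regular and commutes with $y$, so $y$ has a single eigenvalue.

**Lemma 3.1.** *The twisted equivariant bounded constructible derived category of $\mathfrak N_d$ is effaceable.*

*Proof.* Let $F\in\mathcal P_d$ be generated as a D-module by a finite-dimensional $G$-stable space $V_0$. Let $\mathfrak a_n\subset\mathcal O_{\mathfrak X_d}$ be generated by the $(\operatorname{tr}x^k)^n$ for $1\le k\le d$. Let $I_n$ be the equivariant complex of D-modules induced from $V_0\otimes\mathcal O/\mathfrak a_n$. Thus
$$R\mathrm{Hom}(I_n,F')=R\mathrm{Hom}_{\mathcal O}(V_0\otimes\mathcal O/\mathfrak a_n,F')^G.$$

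The underlying complex of $I_n$ is a filtered Koszul–Chevalley complex. Its associated graded is $V_0$ tensored with the Koszul complex of the generators of $\mathfrak a_n$ and the entries of the moment map. These $d+d^2$ functions cut out $\Lambda$, which has codimension $d+d^2$. Hence $I_n\in\mathcal P_d$.

For large $n$ there are compatible surjections $I_n\to F$. For $F'\in\mathcal P_d$ and $i>0$, we have
$$\varinjlim_n\operatorname{Hom}(I_n,F'[i])=\operatorname{Hom}_G(V_0,H^i_{\mathfrak N_d}(F'))=0,$$
because $F'$ is supported on $\mathfrak N_d$. ∎

### 3.2. Fourier transform and restriction

On $\Lambda$ the commutator $[x,y]$ has rank at most one, so $x$ and $y$ are simultaneously triangularizable [GG, §2]. In particular $\operatorname{tr}xy=0$, and sheaves with singular support in $\Lambda$ are monodromic along $\mathfrak{gl}_d$.

Fourier transform along $\mathfrak{gl}_d$ therefore identifies $\mathcal P_d$ with the category $\mathcal M_d$ of twisted equivariant perverse sheaves in the variables $(y,v)$ whose singular support lies in $\Lambda$. It preserves characteristic cycles [Br].

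Equivariance for the centre of $G$ makes these sheaves monodromic in $v$ as well. Fourier transform in $v$, followed by transposition, gives an equivalence $\iota:\mathcal M_d^\kappa\to\mathcal M_d^{-\kappa}$. It exchanges $\Lambda_d^+$ and $\Lambda_d^-$.

For a composition $\alpha$ of $d$, define $\mathcal M_\alpha$ in the same way for $G_\alpha=\prod GL_{\alpha_k}$ acting on $\prod\mathfrak X_{\alpha_k}$. Zero parts are ignored. Let $\Omega_\alpha\subset\prod\mathfrak X_{\alpha_k}$ be the classically open set where, for $k<k'$, every eigenvalue of $y_k$ has smaller real part than every eigenvalue of $y_{k'}$. Then $\Omega_\alpha/G_\alpha$ is an open substack of $\mathfrak X_d/G$.

Restricting a covector to $\Omega_\alpha$ replaces $x$ by its block diagonal part. The block projections are polynomials in $y$. By simultaneous triangularization, the diagonal blocks of $x$ are therefore nilpotent, and in particular traceless.

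So the restriction of $F\in\mathcal M_d$ to $\Omega_\alpha$ is locally constant under translating the $y_k$ by scalars. Every orbit of these translations meets $\Omega_\alpha$ in a nonempty convex set. Hence this restriction, shifted to be perverse, extends uniquely to an object
$$\operatorname{Res}_\alpha F\in\mathcal M_\alpha.$$
The functors $\operatorname{Res}_\alpha$ are exact and transitive. They commute with Verdier duality and with $\iota$.

A *signed composition* is a composition with a sign $\epsilon_k$ on each part. Its *type* is $(\mu;\nu)$, where $\mu$ lists the plus parts and $\nu$ the minus parts.

**Lemma 3.2.** *If $\alpha$ has type $(\mu;\nu)$, then $c_{\mu;\nu}(F)$ is the multiplicity of $\prod_k\Lambda_{\alpha_k}^{\epsilon_k}$ in the characteristic cycle of $\operatorname{Res}_\alpha F$.*

*Proof.* Take points of the $\Lambda_{\alpha_k}^{\epsilon_k}$ whose $y_k$ have pairwise different eigenvalues. The equations $x_{kl}y_l-y_kx_{kl}=-v_kj_l$ determine the off-diagonal blocks of $x$ uniquely. They vanish unless $\epsilon_k=+$ and $\epsilon_l=-$, so $x$ is nilpotent.

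The $G$-saturation of these points is irreducible of dimension $d^2+d$. Its closure $\Lambda'_{\mu;\nu}$ is therefore a component of $\Lambda$. A generic point determines $(\mu;\nu)$, through the generalized eigenspaces of $y$ and the vanishing of the $v_k$. Thus $\Lambda'_{\mu;\nu}=\Lambda_{\pi(\mu;\nu)}$ for a permutation $\pi$ of the bipartitions.

The sum of the plus blocks is $x$-stable and contains $v$. Generically it has type $\mu$, with quotient of type $\nu$. So $\mathcal O_{\pi(\mu;\nu)}\subset\overline{\mathcal O}_{\mu;\nu}$. A permutation of a finite poset satisfying $\pi(p)\le p$ for all $p$ is the identity. ∎

### 3.3. A basis with known characters

By Kashiwara's index theorem, $\operatorname{ch}F$ depends only on the function $\chi_F$ of stalk Euler characteristics. In this way $\operatorname{ch}$ identifies the integer-valued invariant functions on $\mathfrak N_d$ with the bisymmetric functions of degree $d$, independently of $\kappa$.

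Let $a=(a_1,\dots,a_r)$ and $b=(b_1,\dots,b_s)$ have total sum $d$. Consider triples $(x,v,E_\bullet)$, where $E_\bullet$ is a flag with successive quotients of dimensions $a_1,\dots,a_r,b_1,\dots,b_s$, and
$$xE_i\subset E_{i-1},\qquad v\in E_r.$$
For $\kappa=0$, let $\mathcal K_{a,b}$ be the direct image on $\mathfrak N_d$ of the constant perverse sheaf on this smooth variety.

**Lemma 3.3.** *We have $\operatorname{ch}\mathcal K_{a,b}=e_b(X)e_a(Y)$, where $e_a=\prod e_{a_i}$ is a product of elementary symmetric functions.*

*Proof.* Over regular $x$, the complex vanishes unless all $a_i,b_i\le1$. In that case it is the constant perverse sheaf on the subbundle $v\in\ker x^{|a|}$. So $\Lambda_d^+$ occurs exactly when all $a_i\le1$ and $b=0$. Similarly, $\Lambda_d^-$ occurs exactly when all $b_i\le1$ and $a=0$. The multiplicity is then one.

The Fourier transform of $\mathcal K_{a,b}$ is the analogous direct image for the conditions $yE_i\subset E_i$ and $v\in E_r$. Over $\Omega_\alpha$, every $y$-stable flag splits into blocks. The restriction to $\Omega_\alpha$ is therefore the sum of the transforms of $\boxtimes_k\mathcal K_{a^k,b^k}$, over all decompositions $a=\sum a^k$, $b=\sum b^k$ with $|a^k|+|b^k|=\alpha_k$.

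By Lemma 3.2, $c_{\mu;\nu}$ counts pairs of $0$–$1$ matrices with margins $(a,\mu)$ and $(b,\nu)$. This is the coefficient of $m_\nu(X)m_\mu(Y)$ in $e_b(X)e_a(Y)$. ∎

## 4. Proof of Theorem B

Assume $\kappa\notin\mathbb Z$. Then $\mathcal M_1\simeq\mathrm{Vect}$. Its simple object is a Kummer sheaf in $v$, with characteristic cycle $\Lambda_1^++\Lambda_1^-$.

### 4.1. The KZ functor

Let $f=\det(v,yv,\dots,y^{d-1}v)$. On $\{f\ne0\}$ the group $G$ acts freely, with quotient the symmetric power $\mathbb C^{(d)}$, and $f$ trivializes the twist. So $F\in\mathcal M_d$ gives a perverse sheaf $F^\circ$ on $\mathbb C^{(d)}$.

Over this locus, covectors in $\Lambda$ are pulled back from $\mathbb C^{(d)}$. Thus $j=0$ and $x\in\mathbb C[y]$. Being nilpotent, $x$ is traceless on each generalized eigenspace of $y$. Hence $F^\circ$ is locally constant when clusters of points are translated independently. In particular, it is constructible for the stratification by multiplicities.

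Let $C_\alpha\subset\mathbb C^{(d)}$ be the contractible open set corresponding to $\Omega_\alpha$. There $f$ differs from the product of the functions $f$ of the blocks by a nonvanishing product of resultants. So $F^\circ\cong(\operatorname{Res}_\alpha F)^\circ$ on $C_\alpha$, canonically up to a scalar. Nonzero scalars will never matter below.

Let $\mathrm{KZ}(F)$ be the fibre of the local system $F^\circ[-d]$ on $C_{(1^d)}$. The braid group acts on it by monodromy.

**Lemma 4.1.** *The braid generators satisfy $(\beta_i-1)(\beta_i+q^{\pm2})=0$, with a fixed sign. The resulting exact functor $\mathrm{KZ}:\mathcal M_d\to H_d\text{-mod}$ lifts subobjects.*

*Proof.* By restriction, it suffices to prove the relation for $d=2$. Write the traceless part of $y$ as $\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$. Put
$$u=a^2+bc,\qquad\vartheta=u\partial_u,\qquad\Delta=\tfrac14\partial_a^2+\partial_b\partial_c.$$
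Here $f=cv_1^2-2av_1v_2-bv_2^2$. For a section $h$ of $F^\circ$, direct calculation gives
$$\Delta(f^sh)=f^s\,u^{-1}\vartheta(\vartheta+s+\tfrac12)h.$$

The operator $\Delta$ acts locally nilpotently on $F$, since the Fourier transform of $F$ has nilpotent support. For a suitable $s\in\pm\kappa+\mathbb Z$, the section $f^sh$ extends to a global section of $F$. Consequently, for some $k$,
$$\prod_{i=0}^{k-1}(\vartheta-i)(\vartheta-i+s+\tfrac12)\,h=0.$$
This polynomial divides the entire function $(e^{2\pi i\vartheta}-1)(e^{2\pi i\vartheta}+e^{-2\pi is})$, which proves the relation. A scalar multiple of $\beta_i$ thus satisfies the relation of $H_d$.

Finally, restriction of perverse sheaves to an open set lifts subobjects, and $\mathcal M_d$ is closed under subobjects. ∎

**Lemma 4.2.** *If $q$ is transcendental, $\mathrm{KZ}$ is an equivalence.*

*Proof.* We first show by induction that $\mathrm{KZ}$ kills no simple $F$. Let $d\ge2$. If $\operatorname{Res}_{(a,b)}F\ne0$ for some $a,b>0$, it has a simple subquotient $F'\boxtimes F''$, and induction applies.

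Otherwise Lemma 3.2 puts the singular support of $F$ in $\Lambda_d^+\cup\Lambda_d^-$. The cohomology sheaves of $F$ are then locally constant on each simply connected set $\{y\}\times(\mathbb C^d\setminus0)$. But the centre of $G$ forces monodromy $q^{\pm2d}\ne1$ under scaling of $v$, and forces vanishing at $v=0$. Hence $F=0$.

By (F1), $\mathrm{KZ}$ is now fully faithful, with image closed under subquotients. Since $H_d$ is semisimple, it remains to find one simple object for each partition of $d$.

Take $\mu_1>\dots>\mu_r>0$ and $\nu_1>\dots>\nu_r\ge0$ of total sum $d$. Such pairs correspond to partitions of $d$ by Frobenius coordinates. For an automorphism $g$ of $\bigoplus\mathbf O/t^{\mu_i+\nu_i}$, the element $g_{ik}t^{\nu_k}$ is divisible by $t^{\nu_i+1}$ whenever $k\ne i$. So $gv=v$ forces $g_{ii}\equiv1\pmod t$. The summands have distinct lengths, so $g$ is unipotent. Thus each of these orbits carries a twisted local system. ∎

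### 4.2. Weight functors

From now until the end of §4, either $\kappa\in\mathbb Q\setminus\mathbb Z$ or $q$ is transcendental. Then $\mathcal M_d$ is the module category of a finite-dimensional algebra.

In the transcendental case this is Lemma 4.2. In the rational case, $\mathcal P_d$ is a direct summand of the category of perverse sheaves equivariant for the connected cover $\{(g,z):\det g=z^\ell\}$. For a connected group with finitely many orbits, that category is such a module category by Vilonen's theorem [LW, Theorem 3.4].

So exact functors to vector spaces are corepresented by projectives, and are determined up to isomorphism by their dimensions on simple objects. The simple objects of $\mathcal M_\alpha$ are external products. By Künneth, external products of projectives are projective. Hence $\mathcal M_\alpha$ is the Deligne tensor product of the $\mathcal M_{\alpha_k}$.

Consider $\mathrm{Re}:\mathbb C^{(d)}\to\mathbb R^d/\mathfrak S_d$. Define
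$$\omega_d^+(F)=R\Gamma_c(\mathrm{Re}^{-1}(0),F^\circ),\qquad\omega_d^-=\omega_d^+\circ\iota.$$

**Lemma 4.3.** *The complex $\omega_d^\pm(F)$ lies in degree zero. Its dimension is the multiplicity of $\Lambda_d^\pm$ in the characteristic cycle of $F$.*

*Proof.* It suffices to treat the plus sign, and the case $d=1$ is clear. Splitting off the centre of mass leaves a perverse sheaf $F_0$ on the space of configurations $a+ib$ with sum zero. Let $p_2=\operatorname{tr}y^2$, so that $\operatorname{Re}p_2=|a|^2-|b|^2$.

Scaling $a$ fibres the set $\{0<|a|\le|b|\}$ into half-open intervals, each contained in a stratum. This set therefore contributes no compactly supported cohomology. Hence
$$\omega_d^+(F)=R\Gamma_c(\{\operatorname{Re}p_2\le0\},F_0).$$
By duality and contraction to the origin, the dual of this complex is $(R\Gamma_{\operatorname{Re}p_2\le0}\mathbb DF_0)_0$.

At the origin, the covector $-dp_2$ corresponds to $x=-2y$. This is regular nilpotent with cyclic vector $v$, so the covector lies on $\Lambda_d^+$ and on no other component. In the present coordinates $\Lambda_d^+$ is the cotangent fibre at the origin, which the graph of $-dp_2$ meets transversally. So the last complex is the microlocal Morse group of $\mathbb DF_0$ along $\Lambda_d^+$. The assertion follows. ∎

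For a signed composition $\alpha$ of type $(\mu;\nu)$, put
$$\omega_\alpha=\big(\boxtimes_k\omega_{\alpha_k}^{\epsilon_k}\big)\circ\operatorname{Res}_\alpha.$$
This is an exact functor, and Lemmas 3.2 and 4.3 give
$$\dim\omega_\alpha(F)=c_{\mu;\nu}(F).\tag{4.1}$$
Fix an isomorphism $\omega_1^+\cong\omega_1^-$. Parts of size one then need no sign, and $\omega_{(1^d)}=\mathrm{KZ}$.

The functor $\omega_d^+$ is nonzero on exactly one simple object, the one attached to the open orbit of $\mathfrak N_d$. There it has dimension one. Moreover,
$$\omega_d^+\not\cong\omega_d^-\qquad\text{if }d\ge2\text{ and }d\kappa\notin\mathbb Z.\tag{4.2}$$
To see this, take the simple object of $\mathcal O_{(1);(d-1)}$. Over regular $x$, it is supported on the line bundle $v\in\ker x$ and has monodromy $q^{\pm2d}\ne1$ around the zero section. Its characteristic cycle contains $\Lambda_d^-$ but not $\Lambda_d^+$.

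**Lemma 4.4.** *There are natural transformations $\mathsf s_d:\omega_d^+\to\mathrm{KZ}$ and $\mathsf m_d:\mathrm{KZ}\to\omega_d^+$ with the following properties.*

1. *For $a+b=d$, the map $\mathsf s_d$ factors through $(\mathsf s_a\boxtimes\mathsf s_b)\operatorname{Res}_{(a,b)}$.*
2. *We have $\mathsf s_d\mathsf m_d=\sum_{w\in\mathfrak S_d}\pm\beta_w$, where the $\beta_w$ are the permutation braids with crossings of one fixed sign.*

*Proof.* Identify $\mathbb R^d/\mathfrak S_d$ with a closed chamber, whose faces are indexed by compositions. The complex $\mathrm{Re}_!F^\circ$ is constant along faces. The preimage of the open star of the face $\alpha$ is $C_\alpha$. There $F^\circ=(\operatorname{Res}_\alpha F)^\circ$, and $\mathrm{Re}$ is the product of the real-part maps of the blocks. By Künneth, the stalk on this face is $\omega_\alpha(F)$ with all signs plus.

Let $\mathsf s_d$ be the generization map from the origin to the open face. It factors through the stalk on the face $(a,b)$. By Künneth again, generization from that face to the open face is $\mathsf s_a\boxtimes\mathsf s_b$. This proves (1).

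Let $C'$ be the set of configurations with distinct imaginary parts. Ordering by imaginary part gives $C'=\mathbb R^d\times iA$, where $A$ is an open chamber. On $C'$ the sheaf $F^\circ$ is constant, say $V[d]$. Let $F'\to F^\circ$ be the extension by zero from $C'$.

Then $\mathrm{Re}_!F'$ is the direct image of the constant sheaf $V$ under $\mathbb R^d\to\mathbb R^d/\mathfrak S_d$. Its generization map from the origin to the open face is the diagonal $V\to\bigoplus_wV$. On the open face, the $w$-th summand maps to $\mathrm{KZ}(F)$ by $\pm\pi_w$, where $\pi_w$ is parallel transport through the $w$-th component of $C'\cap C_{(1^d)}$.

Identify $V$ with $\mathrm{KZ}(F)$ by $\pi_1$. Let $\mathsf m_d$ be the map induced by $F'\to F^\circ$ on the stalks of $\mathrm{Re}_!$ at the origin. Then $\mathsf s_d\mathsf m_d=\sum\pm\pi_w\pi_1^{-1}$. In the braid $\pi_w\pi_1^{-1}$, the strands move in distinct horizontal layers ordered as their initial real parts. It is therefore a permutation braid. ∎

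### 4.3. Counting natural transformations

Let $\Pi_\alpha$ be the complex representation of $\mathfrak S_d$ induced from the trivial characters of the minus blocks and the sign characters of the plus blocks.

**Lemma 4.5.** *For signed compositions $\alpha,\gamma$,*
$$\dim\operatorname{Hom}(\omega_\alpha,\omega_\gamma)=\dim\operatorname{Hom}_{\mathfrak S_d}(\Pi_\alpha,\Pi_\gamma).$$

*Proof.* We first show that the left side is independent of $\kappa$. Let $Q_\alpha\in\mathcal P_d$ be the projective corepresenting $\omega_\alpha$, where $\alpha$ has type $(\mu;\nu)$. By Lemma 3.1 and (4.1),
$$\chi\,R\mathrm{Hom}(Q_\alpha,F)=c_{\mu;\nu}(F)$$
for every bounded equivariant constructible complex $F$ on $\mathfrak N_d$.

Apply this to the direct image $J_z$ of $\mathbb C$ under a point $z\to\mathfrak N_d/G$. By adjunction, the left side is $\chi_{Q_\alpha}(z)$. The complex underlying $J_z$ is the direct image of a rank-one local system under the orbit map $G\to\mathfrak N_d$. Its Euler function is $\chi(G_z)1_{Gz}$. Therefore
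$$\chi_{Q_\alpha}(z)=\chi(G_z)\,c_{\mu;\nu}(1_{Gz}).$$
This is independent of $\kappa$. By (4.1), so is $\dim\omega_\gamma(Q_\alpha)=\dim\operatorname{Hom}(\omega_\alpha,\omega_\gamma)$.

We may now take $q$ transcendental and use Lemma 4.2. On the character $\beta_i\mapsto-q^{\pm2}$, the element $\sum\pm\beta_w$ acts by an integer polynomial in $q^2$ or $q^{-2}$ with constant term $\pm1$. This is nonzero. By Lemma 4.4, this character is the simple object corepresenting $\omega_d^+$.

The symmetry $\iota$ preserves $\dim\mathrm{KZ}$, so $\omega_d^-$ is also corepresented by a character. For $d\ge2$ it is the other character, by (4.2). Since $\mathrm{KZ}$ commutes with restriction, $Q_\alpha$ corresponds to the induced product of these characters. These induced modules deform the $\Pi_\alpha$, up to a simultaneous sign twist. ∎

**Lemma 4.6.** *We have $\operatorname{End}(\mathrm{KZ})=H_d$. The spaces $\operatorname{Hom}(\omega_d^\epsilon,\mathrm{KZ})$ and $\operatorname{Hom}(\mathrm{KZ},\omega_d^\epsilon)$ are lines. Their generators $\mathsf s_d^\epsilon,\mathsf m_d^\epsilon$ have the following properties.*

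1. *For $a+b=d$, they factor through $\mathsf s_a^\epsilon\boxtimes\mathsf s_b^\epsilon$ and $\mathsf m_a^\epsilon\boxtimes\mathsf m_b^\epsilon$, respectively.*
2. *After rescaling, and possibly applying the automorphism of §2 to all $H_d$ at once, $\mathsf s_d^-\mathsf m_d^-$ is the symmetrizer and $\mathsf s_d^+\mathsf m_d^+$ is the antisymmetrizer.*

*Proof.* Let $Q$ corepresent $\mathrm{KZ}$. The submodule $H_d\cdot\mathrm{id}_Q\subset\mathrm{KZ}(Q)$ lifts to a subobject of $Q$ through which $\mathrm{id}_Q$ factors. So $H_d\to\operatorname{End}(\mathrm{KZ})$ is onto. By Lemma 4.5 the target has dimension $d!$, and the stated Hom spaces are lines.

The $\beta_w$ form a basis of $H_d$, so $\mathsf s_d\mathsf m_d\ne0$ by Lemma 4.4. That lemma gives (1) for $\mathsf s^+$. Apply it at $-\kappa$ and use the operation $\omega\mapsto\omega(\mathbb D\,\cdot)^*$. This operation reverses natural transformations and commutes with restriction and external products. It preserves the isomorphism class of each $\omega_\alpha$, by (4.1). We obtain (1) for $\mathsf m^+$. Applying $\iota$ gives (1) for the minus sign, and also $\mathsf s_d^-\mathsf m_d^-\ne0$.

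Since the Hom spaces are lines, $\mathsf s_d^\epsilon\mathsf m_d^\epsilon$ spans a two-sided ideal. It is therefore a multiple of the symmetrizer or the antisymmetrizer. By (1) with $a=2$, the case $d=2$ determines which.

If $q^2=-1$, the two coincide and we are done. Otherwise $\mathsf s_2^\epsilon\mathsf m_2^\epsilon$ is a nonzero multiple of an idempotent. Since $\operatorname{End}(\omega_2^\epsilon)=\mathbb C$, the functor $\omega_2^\epsilon$ is the image of that idempotent. The two signs give different idempotents by (4.2). ∎

### 4.4. End of the proof

Regard a weight $\xi\in\mathbb N^{M+N}$ of sum $d$ as a signed composition, with minus signs on its first $M$ parts and plus signs on the rest. Put $\omega=\bigoplus_\xi\omega_\xi$ and $A=\operatorname{End}(\omega)$. Since $\omega$ is corepresented by a projective, $\omega:\mathcal P_d\to A\text{-mod}$ is a Serre quotient functor.

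External products give $\mathsf s_\xi:\omega_\xi\to\mathrm{KZ}$ and $\mathsf m_\xi:\mathrm{KZ}\to\omega_\xi$, with $\mathsf s_\xi\mathsf m_\xi=z_\xi$. The image of
$$\operatorname{Hom}(\mathrm{KZ},\omega_\xi)\to H_d,\qquad\phi\mapsto\mathsf s_\xi\phi,$$
contains $z_\xi H_d$. Both this ideal and the source have dimension $\dim\Pi_\xi$, by Lemma 4.5. So the map is an isomorphism onto $z_\xi H_d$, taking $\mathsf m_\xi h$ to $z_\xi h$. The same holds for every signed composition.

Thus $A$ acts on $\operatorname{Hom}(\mathrm{KZ},\omega)=\mathbb T$. Suppose $\gamma$ is obtained by splitting one block of $\xi$. Lemma 4.6(1) gives transformations $\omega_\xi\to\omega_\gamma$ and $\omega_\gamma\to\omega_\xi$. They act as the inclusion $z_\xi H_d\subset z_\gamma H_d$ and as $z_\gamma h\mapsto z_\xi h$.

Since parts of size one have no sign, these maps account for the odd generators in (S1) as well as the even ones. So the image of $A$ in $\operatorname{End}\mathbb T$ contains $S_q(M|N,d)$. By Lemma 4.5, $\dim A=\dim S_q(M|N,d)$. Hence $A\cong S_q(M|N,d)$.

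The character formula is (4.1). If $M,N\ge d$, every bipartition occurs as a type, so $\omega$ kills no nonzero object. This proves Theorem B. ∎

## 5. From the nilpotent cone to Gaiotto categories

In §§5–6, $\kappa$ is rational with denominator $\ell$. We allow $\kappa=0$, with $\ell=1$. Throughout, $0\le m<N$.

### 5.1. The t-structure and translations

For $\theta=(\theta_{m+2},\dots,\theta_N)$, define $i_\theta:\mathrm{Gr}_{m+1}\to\mathrm{Gr}_N$ by $L'\mapsto L'\oplus\bigoplus_it^{\theta_i}\mathbf O\varepsilon_i$. Put
$$\delta_m(\theta)=\sum_{i\ge m+2}(2i-m-2)\theta_i,\qquad r_\theta=i_\theta^![\delta_m(\theta)].$$
Every $U_m(\mathbf K)$-orbit meets the image of some $i_\theta$, so the $r_\theta$ are jointly conservative.

An equivariant object $F$ lies in $\mathcal G_m$ exactly when all $r_\theta F$ are bounded holonomic complexes with finite-dimensional support, and almost all are zero. They are then regular, since $GL_m(\mathbf O)$ has finitely many orbits in each Schubert variety of $\mathrm{Gr}_{m+1}$. The bounded t-structure of [TY1, §§3.4, 5.3], whose construction does not use genericity, is given by
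$$F\ge0\iff r_\theta F\ge0\ \text{ for all }\theta.$$

Let $P_m=GL_m\ltimes R_m$, the stabilizer of $\varepsilon_{m+1}$ in $GL_{m+1}$. It preserves $(U_m,\psi)$. Let $\mathcal G_m^+\subset\mathcal G_m$ be the full subcategory of $P_m(\mathbf O)$-equivariant objects.

This subcategory is stable under truncation. Indeed, the same condition defines a t-structure on the presentable $P_m(\mathbf O)$-equivariant category, generated by shifted $!$-averages of skyscrapers. The forgetful functor and its right adjoint $\mathrm{Av}_*$ commute with the $r_\theta$. Both are therefore left t-exact, so the forgetful functor is t-exact.

Let $\sigma^i\tau^k$ denote translation by
$$\operatorname{diag}(\underbrace{t^{i+k},\dots,t^{i+k}}_m,t^k,\dots,t^k),$$
followed by the shift $[-kN(N-m-1)]$. This matrix centralizes $GL_m$ and preserves $(U_m(\mathbf K),\psi)$. It changes the equivariant structure of the determinant bundle by the character $\det^{\pm(i+k)}$ of $GL_m$. Hence $\sigma^i\tau^k$ is a t-exact autoequivalence of $\mathcal G_m$ whenever $\ell\mid i+k$.

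Every $F\in\mathcal G_m$ is $t^nR_m(\mathbf O)$-equivariant for large $n$, as one checks on the finitely many nonzero $r_\theta F$. Therefore
$$\sigma^i\tau^kF\in\mathcal G_m^+\qquad\text{for }i\gg0,\ \ell\mid i+k.\tag{5.1}$$

### 5.2. The case $m=N-1$

Let $\mathcal U\subset\mathfrak N_d$ be the open set where $E/\mathbf Ov$ is generated by $N-1$ elements. By §3.1, it is the union of the $\mathcal O_{\mu;\nu}$ for which $\mu$ has at most $N$ parts and $\nu$ at most $N-1$. Let $\mathrm{Gr}^d$ be the variety of lattices $L\subset L_0$ of degree $d$.

**Proposition 5.1.** *Shifted pull-back along $L\mapsto(L_0/L,\varepsilon_N)$ identifies twisted equivariant perverse sheaves on $\mathcal U$ with the objects of $\mathcal G_{N-1}^{+,\heartsuit}$ supported on $\mathrm{Gr}^d$. The category $\mathcal G_{N-1}^+$ is effaceable.*

*Proof.* Let $Z$ parametrize a nilpotent $x$ and a surjection of $\mathbf O$-modules $\pi:\mathbf O^N\to E$. Then $Z/G=\mathrm{Gr}^d$, and the determinant twists agree. The map $Z\to\mathcal U$ given by $(x,\pi)\mapsto(x,\pi(\varepsilon_N))$ is smooth and surjective.

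Its fibres are $P_{N-1}(\mathbf O)$-orbits. Indeed, two surjections $\mathbf O^{N-1}\to E/\mathbf Ov$ differ by an automorphism of $\mathbf O^{N-1}$. The remaining difference takes values in $\mathbf Ov$ and is removed by $R_{N-1}(\mathbf O)$.

The action factors through a finite-dimensional congruence quotient $\bar P$. Its stabilizers are open in affine spaces. Thus $\bar P\times Z\to Z\times_{\mathcal U}Z$ is smooth and surjective with connected fibres. Pull-back of perverse sheaves along it is fully faithful [BBD, 4.2.5], so equivariant structures are the same as descent data. This proves the first assertion.

When $L\subset tL_0$, the stabilizer of $\pi$ consists of matrices congruent to $1$ modulo $t$, so it is unipotent. Over this locus, the fibres of $\mathrm{Gr}^d/\bar P\to\mathcal U/G$ are classifying stacks of unipotent groups. Pull-back is therefore fully faithful on complexes supported there.

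A power of $\tau^\ell$ moves the supports of any two objects into $\{L\subset tL_0\}$. Any class $F\to F'[i]$ then descends to $\mathcal U/G$. There it can be effaced by Lemma 3.1 and (F2), and we pull back the effacing epimorphism. ∎

Let $W_{N-1}:\mathcal P_d\to\mathcal G_{N-1}^{+,\heartsuit}$ be restriction to $\mathcal U$ followed by this pull-back.

### 5.3. Lowering $m$

**Proposition 5.2.** *For $1\le m<N$, let $\Phi_m$ be $!$-averaging for $(R_m(\mathbf K),\psi)$, shifted by $[-d]$ on lattices of degree $d$. Then $\Phi_m:\mathcal G_m^+\to\mathcal G_{m-1}^+$ is t-exact and has a fully faithful right adjoint. Its kernel is $\sigma\tau^{-1}\mathcal G_m^+$, the subcategory of $t^{-1}R_m(\mathbf O)$-equivariant objects.*

*Proof.* Write $R=R_m$. Its elements are row vectors $r$, and $\psi(r)=\operatorname{Res}(r\varepsilon_m)$.

*Step 1: the adjunction.* Let $\mathcal C$ be any presentable category with a strong action of $GL_m(\mathbf O)\ltimes R(\mathbf K)$. Put
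$$\Gamma_n=\{g\in GL_m(\mathbf O):g\varepsilon_m\equiv\varepsilon_m\bmod t^n\},\qquad J_n=\Gamma_n\ltimes t^{-n}R(\mathbf O).$$
Thus $J_0=P_m(\mathbf O)$. Put also $J_\infty=P_{m-1}(\mathbf O)\ltimes R(\mathbf K)$. We have
$$\mathcal C^{J_\infty,\psi}=\varprojlim_n\mathcal C^{J_n,\psi},$$
with $*$-averaging as the transition functors. To see this, take the limit of the invariants of $\Gamma_n\ltimes t^{-k}R(\mathbf O)$ for $n\ge k$, first in $n$ and then in $k$. The diagonal $n=k$ is cofinal.

Fix $n\ge1$. Fourier transform for $t^{-n}R(\mathbf O)/R(\mathbf O)$ makes $\mathcal C^{R(\mathbf O)}$ a $GL_m(\mathbf O)$-equivariant category over $V_n=(\mathbf O/t^n)^m$. Its fibre at $\varepsilon_m$ is $\mathcal C^{t^{-n}R(\mathbf O),\psi}$. The objects supported on $tV_n$ are the $t^{-1}R(\mathbf O)$-equivariant ones.

The complement $V_n^\circ=V_n\setminus tV_n$ is the single orbit $GL_m(\mathbf O)/\Gamma_n$. So, up to shift, $\mathcal C^{J_n,\psi}\to\mathcal C^{J_0}$ is $*$-extension from $V_n^\circ$. It is fully faithful. Its image is the right orthogonal to the $t^{-1}R(\mathbf O)$-equivariant objects, which does not depend on $n$.

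The transition functors for $n\ge1$ are therefore equivalences. Hence $\Psi=\mathrm{Av}_*:\mathcal C^{J_\infty,\psi}\to\mathcal C^{J_0}$ is fully faithful. Its left adjoint $\Phi$ is $!$-averaging and has the stated kernel. By construction, both functors commute with continuous equivariant functors of $\mathcal C$.

We apply this to the category $\mathcal C$ of twisted $(U_m(\mathbf K),\psi)$-equivariant D-modules on $\mathrm{Gr}_N$.

*Step 2: finiteness and exactness.* Fix $\theta=(\theta_{m+1},\theta')$. Let $B\subset\mathrm{Gr}_{m+1}$ be the stratum of lattices meeting $\mathbf K\varepsilon_{m+1}$ in $t^{\theta_{m+1}}\mathbf O\varepsilon_{m+1}$. Projection to $\mathbf K^m$ makes $B$ an ind-vector bundle over $\mathrm{Gr}_m$, whose fibre at $\bar L$ is
$$R(\mathbf K)/\operatorname{Hom}_{\mathbf O}(\bar L,t^{\theta_{m+1}}\mathbf O).$$
The group $R(\mathbf K)$ acts by translations, and the twist comes from $\mathrm{Gr}_m$. Let $F_B$ be the $!$-restriction of $r_{\theta'}F$ to $B$. By Step 1, $F\mapsto F_B$ commutes with $\Phi$ and $\Psi$.

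For $F\in\mathcal G_m^+$, the complex $F_B$ lives over a bounded part of $\mathrm{Gr}_m$, on the image of $t^{-n}R(\mathbf O)$ for large $n$. This image is a vector bundle of rank $mn+m\theta_{m+1}-\deg\bar L$. Its dual fibre is $t^{-\theta_{m+1}}\bar L/t^n\mathbf O^m$. By $R(\mathbf O)$-equivariance, the Fourier transform $\widehat F_B$ is a $GL_m(\mathbf O)$-equivariant complex on $\mathrm{Gr}_m\times V_n$.

Under Fourier transform, $!$-averaging becomes $*$-restriction to $\varepsilon_m$. Transforming back and $!$-restricting to the zero section contributes a shift by minus the rank. Since
$$\delta_{m-1}(\theta)-\delta_m(\theta')=d+m\theta_{m+1}-\deg\bar L,$$
we obtain
$$r_\theta\Phi_mF\cong\widehat F_B\big|_{\mathrm{Gr}_m\times\{\varepsilon_m\}}[-mn].\tag{5.2}$$
The right side is t-exact in $F_B$, because the orbit of $\varepsilon_m$ is open of dimension $mn$.

Conversely, let $F'\in\mathcal G_{m-1}^+$. The complex $r_\theta F'$ is supported where $t^{\theta_{m+1}}\varepsilon_m\in\bar L$. For large $n$, it determines an equivariant complex on $\mathrm{Gr}_m\times V_n^\circ$, normalized as in (5.2). Take its $*$-extension to $\mathrm{Gr}_m\times V_n$ and then the inverse Fourier transform. By Step 1 and (5.2), the result is $(\Psi F'[d])_B$.

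These descriptions show that $\Phi_m$ and its right adjoint $\Psi[d]$ preserve the finiteness conditions. They also show that both are left t-exact, since the condition $\ge0$ is checked by $!$-restriction to strata. Hence $\Phi_m$ is t-exact. ∎

By Step 1, $\Phi_m$ commutes with $\tau^\ell$. For $\kappa=0$, the unshifted functor $\Phi$ also commutes with right convolution by $GL_N(\mathbf O)$-equivariant sheaves. Define
$$W_m=\Phi_{m+1}\cdots\Phi_{N-1}W_{N-1}:\mathcal P_d\to\mathcal G_m^\heartsuit.$$
We use the same symbol on complexes and on $\bigoplus_d\mathcal P_d$.

**Corollary 5.3.** *The functor $W_m$ lifts subobjects. For every $F\in\mathcal G_m^\heartsuit$ there are $i,k\in\ell\mathbb Z$ such that $\sigma^i\tau^kF$ lies in the essential image of $W_m$. Moreover, $\mathcal G_m\simeq D^b(\mathcal G_m^\heartsuit)$.*

*Proof.* By (5.1), $\mathcal G_m$ is the increasing union of the categories $\sigma^{-n}\tau^n\mathcal G_m^+$. For $m\ge1$, each is the kernel of a t-exact functor on the next, by Proposition 5.2. For $m=0$, they all coincide. So $\mathcal G_m^{+,\heartsuit}$ is a Serre subcategory of $\mathcal G_m^\heartsuit$. The first assertion now follows from Propositions 5.1 and 5.2 and (F1).

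For the second, use a power of $\sigma^\ell$ to move $F$ into $\mathcal G_m^+$. Lift it through the Serre quotients to $\mathcal G_{N-1}^{+,\heartsuit}$. Then use a power of $\tau^\ell$ to move its support into $\{L\subset L_0\}$, and apply Proposition 5.1.

Finally, effaceability passes from $\mathcal G_{N-1}^+$ to $\mathcal G_m^+$ by (F2), and then to the union $\mathcal G_m$. ∎

In particular, all objects of $\mathcal G_m^\heartsuit$ have finite length.

## 6. Characters of Gaiotto sheaves

We must identify the kernel of $W_m$ and the effect of translations. Both can be read from Euler characteristics, which lets us compute at $\kappa=0$. Put
$$\mathsf R_m=\mathbb Z[X_1^{\pm1},\dots,X_m^{\pm1},Y_1^{\pm1},\dots,Y_N^{\pm1}]^{\mathfrak S_m\times\mathfrak S_N}.$$

**Proposition 6.1.** *There is an injective homomorphism $\operatorname{ch}:K_0(\mathcal G_m)\to\mathsf R_m$ such that:*

1. $\operatorname{ch}(W_mF)=(\operatorname{ch}F)_{m|N}$;
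2. $\operatorname{ch}(\sigma^i\tau^kF)=e_m(X)^ie_N(Y)^k\operatorname{ch}F$;
3. *$\operatorname{ch}\mathrm{IC}_{(\lambda|\theta)}$ is $\pm X^\lambda Y^\theta$ plus lower terms in the mixed order.*

*Proof.* We use the classification of orbits in [TY1, §§3.3, 8.2]. The partial sums of the label (1.1) of $gL_0$ are the minimal valuations of the following minors of $g$:

* the $2i$-th sum comes from rows $I\subset\{1,\dots,m\}$ with $|I|=i$;
* the $(2i+1)$-st sum comes from rows $I\cup\{m+1\}$ with $I$ as above;
* for $k>m$, the $(m+k)$-th sum comes from rows $1,\dots,k$.

The character $\psi$ is trivial on the stabilizer exactly for dominant labels. Stabilizers are connected. Orbits in the closure of an orbit have smaller labels.

*Step 1: reduction to $\kappa=0$.* Let $\chi_F$ be the function of Euler characteristics of $!$-stalks. The group $K_0(\mathcal G_m)$ is spanned by $*$-extensions of rank-one objects on orbits. So $F\mapsto\chi_F$ embeds it in the finitely supported integer functions on dominant weights. For $\kappa=0$, this map is onto.

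The function $\chi_{W_mF}$ is obtained from $\chi_F$ by a linear rule independent of $\kappa$. This is clear for $W_{N-1}$. For $\Phi_m$ it follows from (5.2), because a regular holonomic complex $F$ on a fibre $V$ of the vector bundle satisfies
$$\chi\,R\Gamma_c(V,F\otimes e^{-\psi})=\chi\,R\Gamma_c(V,F)-\chi\,R\Gamma_c(\psi^{-1}(c),F)$$
for generic $c$. Translations also act on functions independently of $\kappa$. It therefore suffices to construct $\operatorname{ch}$ for $\kappa=0$, regarded as a map on functions.

*Step 2: the images of the $\mathcal K_{a,b}$.* Let $\mathcal S_a^n$ be the convolution of the minuscule sheaves on $\mathrm{Gr}_n$ indexed by the $a_i$. It is the direct image of the constant perverse sheaf on the variety of chains $L\subset\dots\subset\mathbf O^n$ whose successive quotients are killed by $t$ and have dimensions $a_i$.

Embed $\mathrm{Gr}_m$ in $\mathrm{Gr}_{m+1}$ by adding $\mathbf O\varepsilon_{m+1}$. Smooth base change gives
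$$W_{N-1}\mathcal K_{a,b}=\mathcal S_b^{N-1}*\mathcal S_a^N.$$

We claim that $r_0W_m\mathcal K_{\varnothing,b}=\mathcal S_b^m$ and that all other $r_\theta$ vanish. This follows by descending induction from (5.2). Indeed, $\mathcal S_b^m$ lies on the zero section of the stratum $\theta_{m+1}=0$. Its Fourier transform at $\varepsilon_m$ is, up to shift, its restriction to $\{\bar L\ni\varepsilon_m\}$. By base change this restriction is $\mathcal S_b^{m-1}[|b|]$, and the shift $[-d]$ in $\Phi_m$ removes $[|b|]$.

Compatibility with convolution now gives
$$W_m\mathcal K_{a,b}=(W_m\mathcal K_{\varnothing,b})*\mathcal S_a^N[-(N-m-1)|a|].\tag{6.1}$$
This vanishes if some $b_i>m$ or some $a_i>N$. Adding a part $m$ to $b$ applies $\sigma$, and adding a part $N$ to $a$ applies $\tau$.

By Lemma 3.3, the map $\operatorname{ch}F\mapsto[W_mF]$ therefore factors through specialization to $m|N$ variables. It extends to a map
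$$\gamma_m:\mathsf R_m\to K_0(\mathcal G_m)$$
that intertwines $e_m(X)$ with $\sigma$ and $e_N(Y)$ with $\tau$.

*Step 3: $\gamma_m$ is bijective.* Let $\mathsf R_m^+\subset\mathsf R_m$ consist of the elements polynomial in $X$. We claim that $\gamma_m$ identifies $\mathsf R_m^+$ with $K_0(\mathcal G_m^+)$.

For $m=N-1$, a function vanishes on $\mathcal U$ exactly when its characteristic cycle contains no conormal to an orbit in $\mathcal U$. This is exactly the vanishing of its specialization to $N-1|N$ variables. The claim follows from Proposition 5.1 by inverting $\tau$.

The inductive step follows from Proposition 5.2:
$$K_0(\mathcal G_{m-1}^+)=K_0(\mathcal G_m^+)/\sigma K_0(\mathcal G_m^+)=\mathsf R_m^+/(e_m(X))=\mathsf R_{m-1}^+.$$
Inverting $\sigma$ and using (5.1) shows that $\gamma_m$ is bijective. Set $\operatorname{ch}=\gamma_m^{-1}$. This proves injectivity, (1) and (2).

*Step 4: leading terms.* For dominant $\xi=(\lambda|\theta)$, let $\mathbf e_\xi\in\mathsf R_m$ be the monomial in elementary symmetric polynomials with leading term $X^\lambda Y^\theta$. Negative powers of $e_m(X)$ and $e_N(Y)$ are allowed.

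By (6.1), the function $\gamma_m(\mathbf e_\xi)$ is supported on lattices $u\operatorname{diag}(g,1)hL_0$. Here $u\in U_m(\mathbf K)$, and $g,h$ lie in the closures of the Cartan double cosets of $t^\lambda,t^\theta$.

Let $I\subset\{1,\dots,m\}$ and $J\subset\{m+1,\dots,N\}$. By Cauchy–Binet, a minor of $\operatorname{diag}(g,1)h$ in rows $I\cup J$ has valuation at least
$$\lambda_1+\dots+\lambda_{|I|}+\theta_1+\dots+\theta_{|I|+|J|}.$$
So $\gamma_m(\mathbf e_\xi)$ is supported on labels $\le\xi$.

Only finitely many dominant weights lie below $\xi$, and $\gamma_m$ is bijective over $\mathbb Z$. Its triangular matrix therefore has diagonal entries $\pm1$, and its inverse is triangular. For every $\kappa$, the function of $\mathrm{IC}_\xi$ equals $\pm1$ at $\xi$ and is supported on labels $\le\xi$. This proves (3). ∎

## 7. Proof of Theorem A

### 7.1. The case $M<N$

Let $\kappa\in\mathbb Q\setminus\mathbb Z$, $\mathcal A=\mathcal G_M^\heartsuit$ and $\mathcal B=\mathrm{Rep}_q(M|N)$. By Corollary 5.3 and Proposition 6.1(3), it suffices to construct an equivalence $\mathcal A\simeq\mathcal B$ preserving characters. The sign in Proposition 6.1(3) is then necessarily plus.

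*Equivalences on subcategories.* By Proposition 6.1, $W_MF=0$ exactly when $(\operatorname{ch}F)_{M|N}=0$. So $W_M$ has the same kernel as the functor of Theorem B. By (F1) and (S2), the essential image of $W_M$ is equivalent to the category of modules with nonnegative weights. This equivalence preserves characters.

For $g=(i,k)\in(\ell\mathbb Z)^2$, let $\mathcal A_g$ be the translate of this image by $\sigma^{-i}\tau^{-k}$. Let $\mathcal B_g$ consist of the modules whose weights $(\lambda|\theta)$ have all entries of $\lambda$ at least $-i$ and all entries of $\theta$ at least $-k$. By (S3) and Proposition 6.1(2), we get character-preserving equivalences
$$\mathcal A_g\simeq\mathcal B_g.$$

Each $\mathcal A_g$ is closed under finite sums and subquotients, and each $\mathcal B_g$ is a Serre subcategory. Every object of $\mathcal A$ lies in some $\mathcal A_g$, and likewise for $\mathcal B$. Simple objects on both sides are determined by their characters. So all these equivalences induce one and the same bijection between the simple objects of $\mathcal A$ and $\mathcal B$.

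*Finite sets of simple objects.* For a finite set $\Sigma$ of simple objects, let $\mathcal A_\Sigma$ and $\mathcal B_\Sigma$ be the Serre subcategories it generates. By (S2) and (S3), $\mathcal B_\Sigma$ is the module category of a finite-dimensional algebra. If $\Sigma\subset\mathcal A_g$, then $\mathcal A_\Sigma\cap\mathcal A_g\simeq\mathcal B_\Sigma$.

We claim that $\mathcal A_\Sigma\subset\mathcal A_g$. Let $Q$ be the minimal projective generator of $\mathcal A_\Sigma\cap\mathcal A_g$, and let $F\in\mathcal A_\Sigma$. Choose $g'$ with $Q\oplus F\in\mathcal A_{g'}$.

The minimal projective generator $Q'$ of $\mathcal A_\Sigma\cap\mathcal A_{g'}$ surjects onto $Q$, since they have the same head. They also have the same length, since both correspond to the minimal projective generator of $\mathcal B_\Sigma$. Hence $Q'\cong Q$. Thus $F$ is a quotient of a sum of copies of $Q$ and lies in $\mathcal A_g$.

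We conclude that $\mathcal A_\Sigma\simeq\mathcal B_\Sigma$, compatibly with the bijection of simple objects.

*Passage to the limit.* Exhaust the simple objects by finite sets $\Sigma_1\subset\Sigma_2\subset\cdots$. Let $A_n,B_n$ be the basic algebras of $\mathcal A_{\Sigma_n},\mathcal B_{\Sigma_n}$. Then $A_n$ is the quotient of $A_{n+1}$ by the common annihilator of the modules with composition factors in $\Sigma_n$. The same holds for $B_n$.

Let $\mathcal I_n$ be the set of isomorphisms $A_n\to B_n$ inducing our bijection. It is nonempty, and is a torsor under a linear algebraic group. Passing to quotients gives maps $\mathcal I_{n+1}\to\mathcal I_n$ compatible with homomorphisms of these groups.

For fixed $n$, the images of the $\mathcal I_{n'}$ with $n'\ge n$ form a descending chain of nonempty closed cosets in $\mathcal I_n$. This chain stabilizes. By the Mittag-Leffler argument, $\varprojlim\mathcal I_n\ne\varnothing$. A compatible family of isomorphisms gives the required equivalence $\mathcal A\simeq\mathcal B$.

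### 7.2. The case $M=N$

The category $\mathcal G_N$ is the union of the twisted $GL_N(\mathbf O)$-equivariant constructible derived categories of $\mathrm{Gr}_N\times(t^{-n}L_0/t^nL_0)$. The transition functors are direct images under closed embeddings and t-exact smooth pull-backs [BFGT].

In Proposition 5.1, replace $Z$ by $Z\times\mathbb C^d$ and map $(x,\pi,v)$ to $(x,v)$. The image is the union of the $\mathcal O_{\mu;\nu}$ for which both partitions have at most $N$ parts. The fibres are $GL_N(\mathbf O)$-orbits. The stabilizers are connected, and are unipotent when $L\subset tL_0$.

The quotient by $G$ parametrizes pairs $(L\subset L_0,\ v\in L_0/L)$. Further pull-back to $v\in L_0/t^nL_0$ is fully faithful on complexes, since the fibres are affine spaces. We obtain an exact functor $W_N:\mathcal P_d\to\mathcal G_N^\heartsuit$ that lifts subobjects.

Use the translations
$$\sigma(L,v)=(tL,tv),\qquad\tau(L,v)=(tL,v),$$
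normalized to be t-exact. Their $\ell$-th powers preserve the twist. Given an object, a power of $\sigma^\ell$ moves its support into $\{v\in L_0\}$. The result is invariant under translating $v$ by some $t^nL_0$. A power of $\tau^\ell$ then ensures $L\subset t^nL_0$ on the support, so the object comes from $W_N$. The argument of Proposition 5.1 also gives effaceability. Thus Corollary 5.3 holds for $m=N$.

For $\kappa=0$, the complex $W_N\mathcal K_{a,b}$ is the direct image from the space of chains
$$L\subset\dots\subset L'\subset\dots\subset L_0,\qquad v\in L',$$
with steps $a$ below $L'$ and steps $b$ above it. Adding a step of size $N$ at the bottom applies $\tau$. Adding one at the top applies $\sigma$.

So Step 1 of Proposition 6.1 and the base case of its Step 3 apply, with Euler functions at level $n$ normalized by $(-1)^{nN}$. After inverting both $\sigma$ and $\tau$, they give an injective character map satisfying (1) and (2). Together with Corollary 5.3, this is all that §7.1 used to construct the equivalence. This proves Theorem A for $M=N$. ∎
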